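# The critical point of oriented long-range percolation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study oriented percolation on $\mathbb Z$ in which the edge from $x$ to $x+j$ is open with probability $1-e^{-\beta J(j)}$. When $J(j)$ is of order $j^{-s}$ with $1<s<2$, we show that the percolation probability $\theta$ is continuous in $\beta$ and vanishes at the critical point $\beta_c$. When $J(j)\sim \ell j^{-2}$, we show that it jumps at $\beta_c$ from $0$ to exactly $(\beta_c\ell)^{-1/2}$. This is the universal jump predicted for inverse-square models. Both results rest on a substitute for the uniqueness of the infinite cluster: the probability of an oriented path from $0$ to $n$ converges to $\theta^2$.

## 1 Introduction

One-dimensional systems can have a phase transition when their interactions decay like $j^{-s}$ with $1<s\le2$, and the endpoint $s=2$ is special. Thouless [15] argued that the magnetization of the inverse-square Ising chain is discontinuous. The renormalization group analysis of Anderson, Yuval and Hamann [4] predicts that the size of the jump is fixed by the strength of the tail at the critical point.

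For unoriented percolation on $\mathbb Z$, the transition was established by Newman and Schulman [13]. Aizenman and Newman [3] proved that, if long edges are open with probability about $b/j^2$, then the density $M$ of the infinite cluster either vanishes or satisfies
$$bM^2\ge1. \tag{1.1}$$
See [1] for Ising and Potts models and [9] for shorter proofs. The universal jump is the statement that (1.1) is an equality at the critical point. For $1<s<2$, Berger [5] proved that there is no infinite cluster at criticality, and Hutchcroft [10] made this quantitative.

Our subject is the oriented model, in which paths may only move to the right. The indicators $X_t$ of the sites reached from the origin then form a chain with long memory:
$$\mathbb P(X_t=1\mid X_0,\dots,X_{t-1})=1-\exp\Big(-\beta\sum_{j=1}^t J(j)X_{t-j}\Big),\qquad X_0=1. \tag{1.2}$$
One may think of an epidemic with heavy-tailed transmission delays. Oriented percolation occurs for $1<s<2$ by [13]. The case $s=2$ was raised there and settled by Marchetti, Sidoravicius and Vares [12]. To our knowledge, the percolation probability at the critical point of the oriented model has not been determined.

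Two standard tools are missing. First, the unoriented theory can use the uniqueness of the infinite cluster [2], for which there is no general oriented counterpart, see the discussion in [14]. Second, the block constructions of Bezuidenhout and Grimmett [8] and of Bezuidenhout and Gray [7], recently extended to a class of long-range contact processes in [6], need a space direction in addition to time. Here there is only time, and no finite-range truncation of (1.2) survives.

Write $\theta(\beta J)$ for the probability that the origin reaches infinitely many sites. Our main results, Corollary 3.5 and Theorem 4.2, read
$$\theta(\beta_cJ)=0\quad\text{if } J(j)\asymp j^{-s},\ 1<s<2,\qquad\qquad \theta(\beta_cJ)=\frac1{\sqrt{\beta_c\ell}}\quad\text{if } J(j)\sim\frac{\ell}{j^2}. \tag{1.3}$$
No condition is placed on the short edges, apart from $J>0$.

The main step is Theorem 3.3. It says that a site with an infinite future is connected, with high probability, to a distant site with an infinite past. This allows us to renormalize while losing an arbitrarily small part of the density $\theta$, which is what the exact constant in (1.3) requires.

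Several ingredients have earlier sources. Renormalizing through large clusters goes back to [13, 5]. Deducing from a zero-one law that a surviving process has many ways to continue is an idea of [8]. The cutting arguments at $s=2$ follow the mechanism of [3]. Theorem A.1 is a site-bond version of the theorem of [12], for which we give a self-contained proof.

Section 2 sets up the model. Section 3 describes infinite clusters and derives the stability of percolation under perturbations of the kernel. Section 4 treats the inverse-square kernel. The longer proofs are collected in Section 5, and the auxiliary site-bond model is studied in the Appendix.

## 2 A definition of the model

**Definition 2.1.** A *kernel* is a summable function $J:\{1,2,\dots\}\to[0,\infty)$. The edges $(x,x+j)$, with $x\in\mathbb Z$ and $j\geq1$, are independently open with probability $1-e^{-J(j)}$. We write $x\to y$ if $x=y$ or if there is an increasing path of open edges from $x$ to $y$. We set
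$$U=\{y:0\to y\},\qquad U_t=U\cap[0,t],\qquad \tau=\sup U,\qquad \theta(J)=\mathbb P(\tau=\infty).$$

The kernel $J$ always satisfies the following condition.

**Assumption 2.2.** There are $s\in(1,2]$ and $c_0,C_0>0$ such that $c_0j^{-s}\le J(j)\le C_0j^{-s}$ for all $j\geq 1$.

We put $\ell_*=\liminf j^2J(j)$ and $\ell^*=\limsup j^2J(j)$. Both are infinite when $s<2$.

Let $\mathcal C^+$ be the set of sites that reach infinitely many sites, and $\mathcal C^-$ the set of sites that are reached from infinitely many sites. The model is invariant under reflection combined with reversal of the edges, so each of these sets contains a given site with probability $\theta(J)$. The events $\{0\in\mathcal C^+\}$ and $\{0\in\mathcal C^-\}$ are independent. Since the edges are independent, the shift is mixing.

Let $\mathcal F_t$ be generated by the edges with both ends in $(-\infty,t]$, and let $A(r)=\sum_{j\ge r}J(j)$. The set $U_t$ is $\mathcal F_t$-measurable, and $\tau\le t$ exactly when no open edge joins $U_t$ to $(t,\infty)$. Hence
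$$\mathbb P(\tau\le t\mid\mathcal F_t)=e^{-I_t},\qquad I_t=\sum_{x\in U_t}A(t+1-x). \tag{2.1}$$

**Proposition 2.3.** *The function $\beta\mapsto\theta(\beta J)$ is nondecreasing and upper semicontinuous, hence right-continuous. Moreover $\beta_c=\inf\{\beta:\theta(\beta J)>0\}$ belongs to $(0,\infty)$.*

*Proof.* Monotonicity follows from the usual coupling. By (2.1), $\mathbb P(\tau>t)$ is continuous in $\beta$, and it decreases to $\theta(\beta J)$ as $t\to\infty$. If $\beta A(1)<1$, the expected number of open paths from $0$ is finite, so $\beta_c>0$. For large $\beta$, percolation follows from Theorem A.1 with $\gamma=M=2$, by declaring the site $i$ open when the edge $(i,i+1)$ is open. ∎

## 3 Stability of the percolating phase

In this section we write $\theta=\theta(J)$ and assume that $\theta>0$. We first show that an infinite cluster leaves no macroscopic gap, and then that it is large. Next we use these facts to join a forward cluster to a backward one. Finally, we obtain a sufficient condition for percolation that tolerates small changes of the kernel.

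### 3.1 Growth of an infinite cluster

**Lemma 3.1.** *For every $K\ge1$,*
$$\lim_{m\to\infty}\ \sup_{0\le t\le Km}\ \mathbb P\big(\tau=\infty,\ U\cap(t,t+m]=\emptyset\big)=0.$$

*Proof.* Let $G=\{U\cap(t,t+m]=\emptyset\}$ and $W=|U_t|\,m^{1-s}$. By Assumption 2.2, there are constants $c,C>0$, depending only on $J$ and $K$, such that
$$\mathbb P(G\mid\mathcal F_t)\le e^{-cW},\qquad\text{and}\qquad I_{t+m}\le|U_t|A(m+1)\le CW\ \text{ on }G.$$
For every $w>0$, the probability in the statement is therefore at most
$$e^{-cw}+\mathbb P\big(\tau=\infty,\ \inf_{u\ge m}I_u\le Cw\big).$$
By Lévy's zero-one law, $1-e^{-I_u}\ge\mathbb P(\tau=\infty\mid\mathcal F_u)\to1$ almost surely on $\{\tau=\infty\}$. Thus $I_u\to\infty$ on this event. We let $m\to\infty$ and then $w\to\infty$. ∎

Two sets of size $n^{s/2}$ at distance of order $n$ are joined by an open edge with probability bounded away from zero. The next result, proved in Section 5.1, shows that clusters attain this size.

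**Proposition 3.2.** *There is $c_1>0$ such that $\mathbb P(|U_n|\ge c_1n^{s/2})\ge c_1$ for all $n\ge1$.*

### 3.2 Convergence of the connection probability

The following result, proved in Section 5.2, replaces the uniqueness of the infinite cluster.

**Theorem 3.3.** *As $n\to\infty$, we have $\mathbb P(0\to n)\to\theta^2$ and*
$$\mathbb P\big(0\in\mathcal C^+,\ n\in\mathcal C^-,\ 0\not\to n\big)\longrightarrow0. \tag{3.1}$$

### 3.3 Stability result

We can now state the stability theorem, whose proof is given in Section 5.3.

**Theorem 3.4.** *Let $b>\theta^{-2}$, $j_0\ge1$ and $\varepsilon>0$. There exist $j_1\ge 1$ and $\eta>0$ such that every kernel $J'$ with*
$$|J'(j)-J(j)|\le\eta\quad(j\le j_1),\qquad\qquad J'(j)\ge b/j^2\quad(j\ge j_0)$$
*satisfies $\theta(J')\ge\theta-\varepsilon$.*

The next statement does not assume that $\theta(J)>0$.

**Corollary 3.5.** *The function $\beta\mapsto\theta(\beta J)$ is continuous at every $\beta$ such that $\theta(\beta J)>0$ and $\beta\ell_*\theta(\beta J)^2>1$. If $1<s<2$, it is continuous on $(0,\infty)$ and $\theta(\beta_cJ)=0$.*

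*Proof.* Choose $b$ with $\theta(\beta J)^{-2}<b<\beta\ell_*$. There is $j_0$ such that $\beta'J(j)\ge b/j^2$ for all $j\ge j_0$ and all $\beta'$ near $\beta$. Theorem 3.4, applied to $\beta J$, gives lower semicontinuity at $\beta$. Proposition 2.3 gives upper semicontinuity.

If $s<2$, then $\ell_*=\infty$, so this covers every $\beta$ with $\theta(\beta J)>0$. At the remaining points, upper semicontinuity is enough. Since $\theta(\beta J)=0$ for $\beta<\beta_c$, continuity gives $\theta(\beta_cJ)=0$. ∎

## 4 The particular case of the inverse-square kernel

### 4.1 Lower bound on the percolation probability

We need (1.1) with the oriented percolation probability in place of the larger unoriented density $M$. The proof is in Section 5.4.

**Proposition 4.1.** *If $s=2$ and $\theta(J)>0$, then $\ell^*\theta(J)^2\ge1$.*

### 4.2 Exact size of the jump

**Theorem 4.2.** *Let $J>0$ satisfy $j^2J(j)\to\ell\in(0,\infty)$. Then*
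$$\beta_c\,\ell\,\theta(\beta_cJ)^2=1,$$
*and $\beta\mapsto\theta(\beta J)$ is continuous at every $\beta\neq\beta_c$.*

*Proof.* For $\beta>\beta_c$, Proposition 4.1 applied to $\beta J$ gives $\beta\ell\theta(\beta J)^2\ge1$. By right-continuity, the same holds at $\beta_c$. If the inequality were strict at $\beta_c$, Corollary 3.5 would give $\theta(\beta J)>0$ for some $\beta<\beta_c$, which is impossible. This proves the equality.

For $\beta>\beta_c$, monotonicity now gives $\beta\ell\theta(\beta J)^2>1$, and Corollary 3.5 applies. For $\beta<\beta_c$ the function is zero. ∎

**Remark 4.3.** The jump does not depend on how the transition is crossed. Fix $J(j)$ for $j\ge2$, with $j^2J(j)\to\ell>1$, and let $J(1)$ vary, as in [12]. Theorem A.1 gives percolation for large $J(1)$. If the threshold value of $J(1)$ is positive, the argument above shows that $\theta=\ell^{-1/2}$ there.

**Remark 4.4.** Assumption 2.2 excludes intermediate kernels such as $J(j)=j^{-2}\log(j+1)$. We do not treat them here.

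## 5 Proofs

In this section, $c$ and $C$ are positive constants that may change between occurrences and never depend on $n$, $m$ or $t$.

We use the following restart argument twice. Given integers $t\ge0$, $m\ge1$ and a number $v$, let $x$ be the first site of $U$ in $(t,t+m]$. Set $Z(t,m,v)=1$ if there is no such site, or if $x$ reaches at least $v$ sites of $[x,x+m]$. Otherwise set $Z(t,m,v)=0$.

For each $y$, the event $\{x=y\}$ belongs to $\mathcal F_y$, while the edges inside $[y,y+m]$ are independent of $\mathcal F_y$. Hence $Z(t,m,v)$ is $\mathcal F_{t+2m}$-measurable and
$$\mathbb P\big(Z(t,m,v)=1\mid\mathcal F_t\big)\ge\mathbb P(|U_m|\ge v). \tag{5.1}$$
In particular, variables attached to disjoint intervals $(t,t+2m]$ stochastically dominate independent Bernoulli variables with the corresponding parameters.

### 5.1 Proof of Proposition 3.2

Since $|U_n|\ge1$, it is enough to consider large $n$.

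**The case $s<2$.** Let $v(m)\geq 1$ be the largest integer $v$ with $\mathbb P(|U_m|\ge v)\ge\theta/2$. It is nondecreasing in $m$. Fix $k$ so large that
$$\theta k/4\ge(2k)^{s/2},\qquad\mathbb P\big(\mathrm{Bin}(k,\theta/2)<\theta k/4\big)\le\theta/4.$$
By Lemma 3.1, there is $m_0$ such that, for $m\ge m_0$, with probability at least $3\theta/4$ the set $U$ meets all the intervals $(2im,(2i+1)m]$, $0\le i<k$. By (5.1), with probability at least $1-\theta/4$, at least $\theta k/4$ of the variables $Z(2im,m,v(m))$ equal one.

When both events occur, $|U_{2km}|\ge\theta k\,v(m)/4$. Therefore
$$v(2km)\ge(2k)^{s/2}v(m),\qquad m\ge m_0.$$
Iteration and monotonicity give $v(n)\ge cn^{s/2}$.

**The case $s=2$.** We show that a cluster of low density has too many opportunities to die. Let $C_1\ge1$ satisfy $A(r)\le C_1/r$ for all $r$, and put $\rho=1/(2C_1)$. For $t\ge0$, define
$$r_t=t+1-\max U_t,\qquad N_t(r)=|U\cap(t-r,t]|.$$
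Call $t$ *sparse* if $N_t(r)\le\rho r$ for all $r\ge1$. This event belongs to $\mathcal F_t$.

Since $N_t(r)=0$ for $r<r_t$, summation by parts gives
$$\sum_{x\in U_t}\frac1{t+1-x}=\frac{N_t(t+1)}{t+1}+\sum_{r=r_t}^{t}\frac{N_t(r)}{r(r+1)}. \tag{5.2}$$
If $t\le n$ is sparse, it follows that
$$I_t\le\frac12+\frac12\log\frac{n+1}{r_t}.$$

Let $S_n$ be the number of sparse $t\in(n/2,n]$ with $\max U_t\ge n/4$. Using the last bound and then (2.1), we get
$$
\begin{aligned}
\mathbb E[S_n]&\le e^{1/2}\sum_{t\le n}\mathbb E\Big[e^{-I_t}\Big(\frac{n+1}{r_t}\Big)^{1/2}\mathbf 1_{\{\max U_t\ge n/4\}}\Big]\\
&=e^{1/2}\,\mathbb E\Big[\mathbf 1_{\{n/4\le\tau\le n\}}\sum_{t=\tau}^n\Big(\frac{n+1}{t+1-\tau}\Big)^{1/2}\Big]\\
&\le4(n+1)\,\mathbb P(n/4\le\tau<\infty)=o(n).
\end{aligned}\tag{5.3}
$$

On the other hand, at most $|U_n|/\rho$ sites of $[0,n]$ fail to be sparse. To see this, take the largest such site $t$ and an interval $(t-r,t]$ containing more than $\rho r$ sites of $U$, and repeat to the left of this interval. The resulting intervals are disjoint, cover all the non-sparse sites, and have total length at most $|U_n|/\rho$.

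Consequently, if $|U_n|\le\rho n/4$ and $U$ meets $[n/4,n/2]$, then $S_n\ge n/4$. By (5.3), this has probability $o(1)$. By Lemma 3.1, $U$ meets $[n/4,n/2]$ with probability at least $\theta-o(1)$. Hence
$$\mathbb P(|U_n|>\rho n/4)\ge\theta-o(1).\qquad∎$$

### 5.2 Proof of Theorem 3.3

**Lower bound.** Put $t=\lfloor n/2\rfloor$ and $U'=\{y\in(t,n]:y\to n\}$. The set $U_t$, the set $U'$, and the edges from $[0,t]$ to $(t,n]$ are independent. An open edge from $U_t$ to $U'$ implies $0\to n$.

Fix $K$, and let $m_i=\lfloor4^{-i-1}n\rfloor$ for $1\le i\le K$. For large $n$, the intervals $(t-3m_i,t-m_i]$ are disjoint and contained in $[0,t]$. Define
$$Z_i=Z\big(t-3m_i,\ m_i,\ c_1m_i^{s/2}\big),$$
and let $H$ be the event that $U$ meets every interval $(t-3m_i,t-2m_i]$. Lemma 3.1 gives $\mathbb P(H)\ge\theta-o(1)$ as $n\to\infty$. By (5.1) and Proposition 3.2, the $Z_i$ dominate independent Bernoulli variables of parameter $c_1$.

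Define $Z_i'$ and $H'$ in the same way from $U'$, after reflection about $t+1/2$. They are independent of the $Z_i$ and of $H$. Thus $\sum_iZ_iZ_i'$ dominates a $\mathrm{Bin}(K,c_1^2)$ variable, and $\mathbb P(H\cap H')\ge\theta^2-o(1)$.

Suppose that $H\cap H'$ occurs and that $Z_i=Z_i'=1$. Then $U_t$ has at least $c_1m_i^{s/2}$ sites in $(t-3m_i,t-m_i]$, and $U'$ has as many in the reflected interval. The sum of $J(y-x)$ over these pairs of sites is at least
$$c_1^2m_i^s\cdot c_0(6m_i)^{-s}=:c_2,$$
which depends on neither $i$ nor $K$. Different indices $i$ use different edges. Hence
$$\mathbb P(H\cap H',\ 0\not\to n)\le\mathbb E\big[e^{-c_2\sum_iZ_iZ_i'}\big]\le\big(1-c_1^2+c_1^2e^{-c_2}\big)^K.$$
Letting $n\to\infty$ and then $K\to\infty$, we obtain $\liminf_n\mathbb P(0\to n)\ge\theta^2$.

**End of the proof.** By mixing, $\mathbb P(0\in\mathcal C^+,n\in\mathcal C^-)\to\theta^2$. By reflection symmetry,
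$$\mathbb P\big(0\to n,\ \text{and }0\notin\mathcal C^+\text{ or }n\notin\mathcal C^-\big)\le2\,\mathbb P(n\le\tau<\infty)\longrightarrow0.$$
Together with the lower bound, these two facts give both assertions. ∎

### 5.3 Proof of Theorem 3.4

We may assume that $\varepsilon<\theta$ and that $\gamma=b(\theta-\varepsilon)^2>1$. It suffices to prove $\theta(J')\ge\theta-2\varepsilon$. Let $\delta$ be given by Theorem A.1 for these $\gamma,\varepsilon$ and for $M=4$.

We use the theorem of Liggett, Schonmann and Stacey [11] in the following form. There is $\delta'>0$ such that any family of $\{0,1\}$-valued variables indexed by $\mathbb Z$ dominates independent Bernoulli variables of parameter $1-\delta$, provided that each variable has mean at least $1-\delta'$ and subfamilies at distance at least $3$ are independent.

**Good blocks.** We have $\mathbb P(0\in\mathcal C^+\cap\mathcal C^-)=\theta^2>0$. By ergodicity, we may fix $w$ such that $[0,w)$ meets $\mathcal C^+\cap\mathcal C^-$ with probability greater than $1-\delta'/2$.

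For $N\ge w$, call $z\in[iN,iN+w)$ an *$i$-hub* if both of the following hold:

- at least $(\theta-\varepsilon)N$ sites $x\in[(i-1)N,iN)$ satisfy $x\to z$;
- at least $(\theta-\varepsilon)N$ sites $y\in[iN,(i+1)N)$ satisfy $z\to y$.

Call $i$ *good* if there is an $i$-hub and if every $i$-hub reaches every $(i+1)$-hub. This event depends only on edges of length less than $2N$ with both ends in $[(i-1)N,(i+2)N)$.

Fix $z\in[0,w)$ and let $N\to\infty$. By (3.1),
$$\mathbb E\Big[\mathbf 1_{\{z\in\mathcal C^+\}}\,\big|\{y\in\mathcal C^-\cap[0,N):z\not\to y\}\big|\Big]=o(N).$$
The ergodic theorem gives $|\mathcal C^-\cap[0,N)|/N\to\theta$. Thus, outside an event of probability $o(1)$, the relation $z\in\mathcal C^+$ implies the second hub condition. The converse also holds outside an event of probability $o(1)$, because $\mathbb P((\theta-\varepsilon)N\le|U|<\infty)\to0$.

The same reasoning applies to $\mathcal C^-$ and the first condition. Hence, with probability $1-o(1)$, the $0$-hubs and the $1$-hubs are exactly the sites of $\mathcal C^+\cap\mathcal C^-$ in $[0,w)$ and $[N,N+w)$ respectively. Applying (3.1) to the $w^2$ pairs of candidates, we conclude that
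$$\mathbb P(0\text{ is good})>1-\delta' \tag{5.4}$$
for all large $N$.

Fix such an $N\ge j_0$ and put $j_1=2N$. The probability in (5.4) is a continuous function of $J(1),\dots,J(j_1)$. So (5.4) remains true under $J'$ when $\eta$ is small. From now on we work under $J'$.

**Long edges.** Condition on all edges of length at most $2N$. For each good $i$, let $z_i$ be the first $i$-hub. Let $P_i\subset[(i-1)N,iN)$ and $Q_i\subset[iN,(i+1)N)$ be the sets of sites in the two hub conditions for $z_i$. If $i$ and $i+1$ are good, then $z_i\to z_{i+1}$.

Now let $i$ and $k\ge i+4$ be good. The edges from $Q_i$ to $P_k$ have lengths in $(2N,(k-i)N)$, so they have not been examined. Their total intensity is at least
$$(\theta-\varepsilon)^2N^2\cdot\frac b{(k-i)^2N^2}=\frac\gamma{(k-i)^2}.$$
If one of them is open, then $z_i\to z_k$. Different pairs $(i,k)$ use disjoint sets of edges.

The good indices and these connections therefore dominate the model of Theorem A.1. With probability at least $1-\varepsilon$, the index $0$ is good and $z_0\in\mathcal C^+$. On that event $P_0\subset\mathcal C^+$. Taking expectations,
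$$N\theta(J')=\mathbb E\big|\mathcal C^+\cap[-N,0)\big|\ge(1-\varepsilon)(\theta-\varepsilon)N.\qquad∎$$

### 5.4 Proof of Proposition 4.1

Suppose that $\theta>0$ and $\ell^*\theta^2<1$. Let $\mathcal C_k^+$ be the set of $x$ that reach some site $y\ge x+k$. Let $\mathcal C_k^-$ be the set of $y$ that are reached from some site $x\le y-k$. Both sets have density $\theta_k=\mathbb P(\tau\ge k)$, which decreases to $\theta$. Fix $k\geq1$ and $\varepsilon>0$ such that
$$a=(\ell^*+\varepsilon)(\theta_k+\varepsilon)\theta_k<1.$$
We introduce the events
$$
\begin{aligned}
L_t&=\{0\to t-k\text{ and the edge }(t-k,t)\text{ is open}\},\\
T_t&=\{|\mathcal C_k^-\cap(t-r,t]|\le(\theta_k+\varepsilon)r\text{ for all }r\ge r_0\},\\
E_t&=\{\text{no open edge joins }U_t\text{ to }\mathcal C_k^+\cap(t,\infty)\}.
\end{aligned}
$$
The first two belong to $\mathcal F_t$. By Theorem 3.3, $\mathbb P(L_t)\to\theta^2(1-e^{-J(k)})>0$. The probability of $T_t$ does not depend on $t$, and it tends to one as $r_0\to\infty$ by the ergodic theorem. We fix $r_0$ so that $\mathbb P(L_t\cap T_t)\ge c$ for all large $t$.

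Since $U\cap[k,\infty)\subset\mathcal C_k^-$, on $T_t$ we have $N_t(r)\le(\theta_k+\varepsilon)r+r_0+k$ for all $r$. Also $A(r)\le(\ell^*+\varepsilon)/r$ for large $r$. By (5.2),
$$I_t\le C+(\ell^*+\varepsilon)(\theta_k+\varepsilon)\log t\qquad\text{on }T_t.$$

The set $\mathcal C_k^+\cap(t,\infty)$ is independent of all edges that start in $(-\infty,t]$. Jensen's inequality therefore gives
$$\mathbb P(E_t\mid\mathcal F_t)=\mathbb E\Big[\exp\Big(-\sum_{y>t}\mathbf 1_{\{y\in\mathcal C_k^+\}}\sum_{x\in U_t}J(y-x)\Big)\,\Big|\,\mathcal F_t\Big]\ge e^{-\theta_kI_t}.$$
Hence $\mathbb P(E_t\cap L_t)\ge ct^{-a}$ for large $t$, and $\sum_t\mathbb P(E_t\cap L_t)=\infty$.

However, $E_t$ and $L_u$ are incompatible when $u>t+k$. Indeed, on $L_u$, let $y$ be the first site beyond $t$ on an open path from $0$ to $u-k$. Then $y\to u$ and $u\ge y+k$. So $y\in\mathcal C_k^+$, and $y$ is joined to $U_t$ by an open edge.

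It follows that $\sum_t\mathbf 1_{E_t\cap L_t}\le k+1$, a contradiction. ∎

## Appendix

## A An oriented site-bond model

Fix $\gamma>1$ and an integer $M\ge2$. Each site of $\mathbb Z$ is closed with probability at most $\delta$, the same for all sites. The bonds $(i,i+1)$ are always open. Each bond $(i,j)$ with $j-i\ge M$ is open with probability $1-e^{-\gamma/(j-i)^2}$. All these variables are independent. Paths are increasing and use only open bonds and open sites, including their endpoints.

**Theorem A.1.** *For every $\varepsilon>0$, there is $\delta>0$ such that $0$ reaches infinitely many sites with probability at least $1-\varepsilon$.*

*Proof.* Choose $\rho\in(0,1/2)$ and $q$ with $1<q<\gamma_1:=\gamma(1-\rho)$, and put $K=\lceil2/\rho\rceil$. Let $D(a,b]$ be the number of sites of $(a,b]$ that are not reached from $0$. Define
$$G_n=\{0\text{ is open, and }D(0,t]\le\rho t/2\text{ for all }1\le t\le n\}.$$
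We prove by induction that $\mathbb P(G_n)\ge1-\eta$ for all $n$, which implies the theorem. The number $\eta\le\varepsilon$ is fixed below, and $\delta$ is chosen after it. Neither depends on $n$.

The case $n=0$ holds if $\delta\le\eta$. Assume the bound for all indices smaller than $n$. In this proof, $\mathcal F_t$ also contains the states of the sites up to $t$.

**Recovery times.** Suppose that $0$ is open. Set $t_0=0$ and
$$t_{k+1}=\inf\{u>t_k:D(t_k,u]\le\rho(u-t_k)\}.$$
By the minimality of each $t_{k+1}$ and induction on $k$, whenever $t_k$ is finite,
$$\text{at least }(1-\rho)r\text{ sites of }(t_k-r,t_k]\text{ are reached, for }1\le r\le t_k+1. \tag{A.1}$$
In particular, $t_k$ is reached. If the site $t_k+1$ is open, then it is reached and $t_{k+1}=t_k+1$; in this case set $B_k=0$. Otherwise set $B_k=t_{k+1}-t_k$. In both cases $D(t_k,t_{k+1}]\le B_k$.

We claim that, for a constant $C_2=C_2(\gamma,\rho,q,M)$, on $\{t_k<n\}$,
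$$\mathbb P(B_k>r\mid\mathcal F_{t_k})\le C_2\,\delta\,(r\vee1)^{-q},\qquad0\le r\le t_k+1. \tag{A.2}$$

**Proof of (A.2).** The factor $\delta$ comes from the requirement that $t_k+1$ be closed. Condition on this event too. We may assume $r\ge M$, by taking $C_2\ge M^q$.

Measure positions from $t_k$. Call $y>M$ *hit* if an open bond joins it to a reached site at a position $\le0$. These events are independent of each other and of all sites and bonds at positive positions. By (A.1) and summation by parts, the total intensity of the bonds that can hit $y$ is at least
$$\gamma_1\sum_{i=0}^{t_k}(y+i)^{-2}\ge\gamma_1\Big(\frac1y-\frac1r\Big).$$
For integers $M\le a\le u\le r$, it follows that
$$\mathbb P\big(\text{no site of }(a,u]\text{ is hit}\big)\le e^{\gamma_1}\Big(\frac{a+1}{u+1}\Big)^{\gamma_1}. \tag{A.3}$$

Put $a_0=M$. For $i\geq1$, let $y_i$ be the first hit site after $a_{i-1}$, and let $a_i=Ky_i$. Say that trial $i$ *succeeds* if the event $G_{a_i-y_i}$ holds for the model started at $y_i$. In that case, the number of unreached sites in $(0,a_i]$ is at most
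$$y_i+\rho a_i/2\le\rho a_i,$$
so $B_k\le a_i$.

The trials use disjoint intervals. If $a_i\le r$, then $a_i-y_i<n$. By the induction hypothesis, such a trial fails with probability at most $\eta$, given $y_i$ and the previous trials.

Let $E_i$ be the event that $a_i\le r$ and the first $i$ trials fail, and put $\mu_i=\mathbb E[a_i^q\mathbf 1_{E_i}]$. Thus $\mu_0=M^q$. Since $q<\gamma_1$, integrating (A.3) gives
$$\mathbb E\big[(y_i\wedge(r+1))^q\,\mathbf 1_{E_{i-1}}\big]\le C_3\,\mu_{i-1},$$
with $C_3=C_3(\gamma_1,q)$. Hence $\mu_i\le\eta K^qC_3\mu_{i-1}$. We now fix $\eta\le\varepsilon$ with $\eta K^qC_3\le1/2$, so that $\mu_i\le2^{-i}M^q$.

If $B_k>r$, then $E_{i-1}\cap\{Ky_i>r\}$ occurs for some $i\ge1$. By Markov's inequality, the probability of this is at most
$$\sum_{i\ge1}K^qC_3\,\mu_{i-1}\,r^{-q}\le2(KM)^qC_3\,r^{-q}.$$
This proves (A.2).

**End of the induction.** Let $\widetilde B_k=B_k\wedge(t_k+2)$ if $0$ is open and $t_k<n$, and $\widetilde B_k=0$ otherwise. Take $\delta\le1/C_2$. By (A.2), we can couple these variables with independent, identically distributed integer variables $Y_k\ge\widetilde B_k$ such that
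$$\mathbb P(Y_k>r)=C_2\delta(r\vee1)^{-q},\qquad r=0,1,2,\dots$$
Since $q>1$, we have $\mathbb E[Y_0]\le C_4\delta$, with $C_4$ independent of $n$ and $\delta$. By the maximal ergodic inequality, with probability at least $1-2C_4\delta/\rho$,
$$Y_0+\dots+Y_k\le\rho(k+1)/2\qquad\text{for all }k\ge0. \tag{A.4}$$

Suppose that $0$ is open and that (A.4) holds. Since $t_k\ge k$, we have $Y_k<t_k+2$. Hence $B_k=\widetilde B_k\le Y_k$ whenever $t_k<n$. For $t\le n$ with $t_k<t\le t_{k+1}$, we obtain
$$D(0,t]\le B_0+\dots+B_k\le\rho(k+1)/2\le\rho t/2.$$
So $G_n$ occurs. Therefore $\mathbb P(G_n)\ge1-\delta-2C_4\delta/\rho$, which is at least $1-\eta$ for a sufficiently small $\delta$ independent of $n$. ∎
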